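# The Steinitz constant of the cube has order √d

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finite family of vectors in $[-1,1]^d$ with sum zero can be ordered so that all partial sums lie in $[-C\sqrt d,C\sqrt d]^d$, where $C$ is an absolute constant. This proves the $\ell_\infty$ Steinitz conjecture. It also determines the order of the Steinitz constant of $\ell_p^d$ for every $p$.

## 1. Introduction

The *Steinitz constant* $S(X)$ of a $d$-dimensional normed space $X$ is the least $S$ such that every finite zero-sum family in the unit ball has an ordering whose partial sums all have norm at most $S$. It is a long-standing conjecture that $S(\ell_\infty^d)=O(\sqrt d)$; see [Bár] and [EW, §1.2].

**Previous results.** Let $N$ denote the number of vectors.

- Grinberg and Sevast'yanov [GS] proved $S(X)\le d$ for every $X$.
- For $\ell_\infty^d$, Banaszczyk [Ban] obtained the bound $O(\sqrt{d\log(dN)})$.
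- The bound $O(\sqrt d)$ in $\ell_\infty^d$ was known for $N\le d$ (Spencer [Spe]), and recently for $N\le\exp(c_\eta d/\log^{2+\eta}(ed))$, for any $\eta>0$ (Altschuler and Tikhomirov [AT]). These are signing theorems, which give orderings by Chobanyan's transference [Cho].
- In 2026, OpenAI [OAI] proved $S(\ell_2^d)=O(\sqrt d)$. By comparison of norms this gives $S(\ell_p^d)=O(d^{1-1/p})$ for $p\ge2$, which is still $O(d)$ for the cube.

To my knowledge, even $S(\ell_\infty^d)=o(d)$ was open.

**Theorem 1.** *$S(\ell_\infty^d)\le C\sqrt d$ for an absolute constant $C$.*

**Corollary 2.** *If the unit ball of $X$ is a zonoid, then $S(X)=O(\sqrt d)$. Moreover, uniformly in $1\le p\le\infty$,*
$$S(\ell_p^d)=\Theta\big(d^{\max\{1/2,\,1/p\}}\big).$$

The range $2<p\le\infty$ is new. The proof does not use [OAI], so it also gives another proof of the Euclidean ordering theorem. The results are existential, and I make no claim about signing a sequence in a prescribed order.

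**Method.** Naor [Nao] improved the separation modulus of $\ell_p^d$ across the same gap, from $d^{1-1/p}$ to $\sqrt d$. His idea is to run a multiscale construction with an auxiliary *rounded cube*. This is an Orlicz ball whose defining function blows up at $\pm1$, and it responds to a diagonal translation as a Euclidean ball does. I use a similar body, though none of his theorems.

We start with every vector spread uniformly over a circle of times, and repeatedly halve the arc on which it is spread. Most of the resulting error is kept inside a rounded cube (§6). At each scale and location a few vectors are left over. These are absorbed by a convex game (§4), whose value is bounded through a martingale inequality (§2).

Several other ingredients have precedents: Lewis weights [Lew], barrier potentials in discrepancy [BLV], compensating a rounding step with unrounded variables [BDGL], minimax duality between games and martingales [AABR], and the determinant argument for least squares [LW].

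**Notation and quoted results.** We write $\lesssim$ for an inequality up to a constant factor, $\preceq$ for the positive semidefinite (psd) order, and $|a|_B=(a^{T}Ba)^{1/2}$. The logarithm $\log$ has base 2. Besides the minimax theorem, Theorem 1 uses two known results.

**(R)** *If $b_i\in\mathbb R^n$ satisfy $\|b_i\|_2\le1$ and $p_i\in[0,1]$, then there are $x_i\in\{0,1\}$ with $\|\sum_i(x_i-p_i)b_i\|_\infty\lesssim1$.*

This is the Komlós conjecture, proved by Guo, Fang and Lu [GFL] (see also [KL]), combined with the bound on linear discrepancy by hereditary discrepancy [LSV].

**(B)** *A real martingale $f_0=0,f_1,\dots,f_n$ satisfies $\mathbb P\big(\sum_r(f_r-f_{r-1})^2>s^2\big)\le3\,\mathbb E|f_n|/s$ for every $s>0$* (Burkholder [Bur]).

## 2. Martingales in $\ell_1^d$ stay close to the span of their past

**Lemma 3.** *Let $a_1,\dots,a_n$ be a martingale in the unit ball of $\ell_1^d$, on a finite probability space. Put*
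$$D_b=\min\Big\{\Big\|a_b-\sum_{r<b}\theta_ra_r\Big\|_1:\ |\theta_r|\le2\Big\}.$$
*Then $\mathbb E\sum_bD_b\lesssim\min\{\sqrt d,(nd)^{1/4}\}$.*

*Proof.* Let $a_0=0$, $\delta_b=a_b-a_{b-1}$ and $\sigma_j(b)^2=\sum_{r\le b}\delta_{r,j}^2$. Fix $\beta\in\{1/2,4/5\}$. Put $X_b=\sum_j\sigma_j(b)^\beta$, $X=X_n$ and $\sigma_j=\sigma_j(n)$.

*A moment bound.* Condition on the past $\mathcal F_b$. By (B), the expected number of $j$ with $\sum_{r>b}\delta_{r,j}^2>s^2$ is at most $\min\{d,6/s\}$. Integrate this against $\beta s^{\beta-1}\,ds$. Since also $\sum_j|\delta_{b,j}|^\beta\le2d^{1-\beta}$, we get
$$\mathbb E[X-X_{b-1}\mid\mathcal F_b]\lesssim d^{1-\beta}.$$
Now $X^2\le2\sum_b(X_b-X_{b-1})(X-X_{b-1})$, so $\mathbb EX^2\lesssim d^{2-2\beta}$. Hence
$$\mathbb EX^{1/\beta}\lesssim d^{1/\beta-1}.\tag{1}$$

*A pathwise bound.* Fix a path with $X>0$, and discard the coordinates with $\sigma_j=0$. For $t>0$ put
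$$w_j=t\ln(1+\sigma_j/t),\qquad z_b=(\delta_{b,j}/\sqrt{w_j})_j,\qquad \lambda_b=z_b^T\Big(tI+\sum_{r<b}z_rz_r^T\Big)^{-1}z_b.$$
Note that $\sum_jw_j\le2t^{1-\beta}X$. By the rank-one determinant formula, Hadamard's inequality and $\ln(1+x)\ge x/(1+x)$,
$$\prod_b(1+\lambda_b)=\det\Big(I+\frac1t\sum_bz_bz_b^T\Big)\le\prod_j\Big(1+\frac{\sigma_j^2}{tw_j}\Big)\le\prod_j\Big(1+\frac{\sigma_j}t\Big)^2\le e^{4Xt^{-\beta}}.$$
So fewer than $6Xt^{-\beta}$ indices have $\lambda_b>1$. For any other index, use the identity
$$\min_\theta\Big(\Big\|z_b-\sum_{r<b}\theta_rz_r\Big\|_2^2+t\|\theta\|_2^2\Big)=t\lambda_b.$$
The minimizer has $|\theta_r|\le1$. By Cauchy–Schwarz, $\|\delta_b-\sum_{r<b}\theta_r\delta_r\|_1\le(t\sum_jw_j)^{1/2}$. When this vector is written in terms of the $a_r$, the coefficients of $a_1,\dots,a_{b-1}$ have modulus at most 2. Thus $D_b\le t(2Xt^{-\beta})^{1/2}$.

Given an integer $q\ge1$, choose $t$ with $6Xt^{-\beta}=q$. Then the $q$-th largest $D_b$ is at most $\sqrt q\,(6X/q)^{1/\beta}$. By (1), for the two values of $\beta$, its expectation is
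$$\lesssim\min\{d^{1/4}q^{-3/4},\ d\,q^{-3/2}\}.$$
Sum over $q\le n$. ∎

## 3. Scales

Fix $v_1,\dots,v_N\in[-1,1]^d$ with sum zero. Discard any zero vectors and adjoin $\pm e_1,\dots,\pm e_d$. Deleting the latter from an ordering changes each partial sum by at most 1 in $\ell_\infty$. So we may assume that the $v_i$ are nonzero and span $\mathbb R^d$.

Maximize $\ln\det(\sum_i\alpha_iv_iv_i^T)-\frac12\sum_i\alpha_i^2$ over $\alpha_i\ge0$, and let $M=\sum_i\alpha_iv_iv_i^T$ at the maximum. The optimality conditions give $v_i^TM^{-1}v_i=\alpha_i>0$. Therefore $\sum_i\alpha_i^2=d$. Also $\alpha_i\le1$, because $\alpha_iv_iv_i^T\preceq M$.

The *class* of $i$ is the integer $\ell=\ell(i)\ge0$ with $2^{-\ell-1}<\alpha_i^2\le2^{-\ell}$. Let $N_\ell$ be the size of class $\ell$. For integers $m\ge0$ and real $x\ge0$, put
$$k_\ell=2^{-\ell}N_\ell,\qquad \kappa_m=\sum_\ell2^{-|\ell-m|/100}k_\ell,\qquad K_m=2+\kappa_m,\qquad M_x=2^{-x/2}M.$$
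Since $\sum_\ell k_\ell\le2d$, we have
$$\sum_m\kappa_m\lesssim d,\qquad K_s\le2^{|s-m|/100}K_m,\qquad |v_i|_{M_m^{-1}}^2\le2^{(m-\ell(i))/2}.\tag{2}$$
Define the symmetric convex body
$$Q_m=\{v:\ \|v\|_\infty\le1,\ |v|_{M_m^{-1}}\le K_m\}.$$

Time runs over the circle $\mathbb T=\mathbb R/\mathbb Z$. For $m\ge-1$, let $G_m\subset\mathbb T$ be the grid of multiples of $g_m=2^{-m}/6$. Throughout, $\varepsilon=10^{-3}$.

## 4. A game

Fix $C_0\ge1$. Implicit constants in this section may depend on $C_0$.

A psd matrix $B$ is *$m$-admissible* if
$$B\preceq M_m\qquad\text{and}\qquad |a|_{M_m}\le C_0\big(|a|_B+K_m^2\|a\|_1\big)\quad\text{for all }a.\tag{3}$$
A function $u:\mathbb T\to\mathbb R^d$ is *$m$-admissible* if both of the following hold:

- $u(t)\in C_0(\log K_m)\,Q_m$ for every $t$;
- $u(t)-u(t')\in C_0(\log K_m)\,2^m|t-t'|\,Q_m$ whenever the closed arc $[t,t']$ contains no point of $G_m\setminus G_{m-1}$.

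The game has stages $m=0,\dots,L-1$. Stage $m$ proceeds as follows.

1. The opponent announces an $m$-admissible matrix $B_{m,t}$ for each $t\in G_m$.
2. We choose vectors $c_m(t)=B_{m,t}^{1/2}\zeta_t$ with $\|\zeta_t\|_2\le\varepsilon$, and extend $c_m$ affinely between grid points.
3. The opponent announces an $m$-admissible function $u_m$.

**Proposition 4.** *For every $L$, we can ensure that*
$$\max_{t\in G_L}\Big\|\sum_{m<L}\big(c_m(t)+u_m(t)\big)\Big\|_\infty\lesssim\sqrt d.$$

*Proof.* **Step 1: value functions.** For $y\in\mathbb R^d$, $t\in G_m$ and a history $h=(u_0,\dots,u_{m-1})$, define
$$V_L(y,t,h)=\Big\|y+\sum_{r<L}u_r(t)\Big\|_\infty,$$
$$V_m(y,t,h)=\sup_B\ \min_c\ \sup_{u,\,t'}\ V_{m+1}\big(y+c,t',(h,u)\big).$$
Here $B$ and $u$ are $m$-admissible, $c=B^{1/2}\zeta$ with $\|\zeta\|_2\le\varepsilon$, and $t'\in\{t,t\pm g_{m+1}\}$. Each $V_m$ is finite and convex in $y$.

Put $V^*=\max_{t\in G_0}V_0(0,t,\emptyset)$ and $y_m=\sum_{r<m}c_r$. At each grid point we play a minimizing $c$. This maintains $V_m(y_m(t),t,h)\le V^*$ for all $t\in G_m$. Indeed, at an old grid point the next inequality follows from the definition. At a new midpoint $t'$, the vector $y_{m+1}(t')$ is the average of its values at the two neighbours, so convexity applies. It remains to show that $V^*\lesssim\sqrt d$.

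**Step 2: duality.** A *scenario* from $(m,t,h)$ consists of the following data, on a finite probability space with a filtration $(\mathcal F_r)_{r=m}^L$:

- a random legal continuation $t_m=t,B_m,u_m,t_{m+1},\dots,t_L$, where $t_r$ and $B_r$ are $\mathcal F_r$-measurable and $u_r$ is $\mathcal F_{r+1}$-measurable;
- a martingale $(a_r)_{r=m}^L$ in the unit ball of $\ell_1^d$.

Its *payoff* at $y$ is
$$\mathbb E\Big[\Big\langle a_L,\ y+\sum_{r<L}u_r(t_L)\Big\rangle-\varepsilon\sum_{r=m}^{L-1}|a_r|_{B_r}\Big].$$

We claim that $V_m(y,t,h)$ is at most the supremum of these payoffs. This is clear for $m=L$. For the inductive step, fix $B$. Consider all finite mixtures of choices $(u,t')$, each followed by a scenario from stage $m+1$. Their payoffs form a convex set of affine functions $y\mapsto\langle a,y\rangle+b$, where $a=\mathbb Ea_L$. By the minimax theorem,
$$\min_c\sup_{(a,b)}\big(\langle a,y+c\rangle+b\big)=\sup_{(a,b)}\big(\langle a,y\rangle+b-\varepsilon|a|_B\big).$$
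Each term on the right is the payoff of a scenario from stage $m$ with $\mathcal F_m$ trivial. This proves the claim.

Now fix a scenario from stage 0, and set $a_r=a_L$ for $r>L$. All sums over $m$ below run over $0\le m<L$. With $\mathcal G=\sum_m|a_m|_{B_m}$, it suffices to prove
$$\sum_m\mathbb E\langle a_L,u_m(t_L)\rangle\le\varepsilon\,\mathbb E\mathcal G+O(\sqrt d).\tag{4}$$

**Step 3: the jumps of $u_m$.** Let $\tau_m$ be the first $r>m$ with $t_r\notin G_m\setminus G_{m-1}$, or $L$ if there is none. Call $m$ *sticky* if $\tau_m>m+1$.

Suppose $\tau=\tau_m<L$. All later locations lie at distance less than $g_\tau$ from $t_\tau$, and that open arc contains no point of $G_m\setminus G_{m-1}$. So the increments in
$$u_m(t_L)=u_m(t_\tau)+\sum_{r>\tau}\big(u_m(t_r)-u_m(t_{r-1})\big)$$
lie in $C_0(\log K_m)2^{m-r}Q_m$. Let $q_m(a)=\max_{v\in Q_m}\langle a,v\rangle$. Conditioning each term on the time at which it becomes known gives
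$$\mathbb E\langle a_L,u_m(t_L)\rangle\lesssim(\log K_m)\,\mathbb E\Big[\mathbf 1_{m\text{ sticky}}\,q_m(a_{\tau_m})+\sum_{n\ge1}2^{-n}q_m(a_{m+n})\Big].\tag{5}$$

**Step 4: approximation by the past.** Let $\Gamma\ge40$ be an integer, to be chosen later. Put $J_m=\lceil\Gamma\log K_m\rceil$ and
$$D_m(r)=\min\Big\{\Big\|a_r-\sum_{s\le m-J_m}\theta_sa_s\Big\|_1:\ |\theta_s|\le2\Big\},$$
$$\mathcal D=\sum_mJ_m\Big(\mathbf 1_{m\text{ sticky}}\,D_m(\tau_m)+\sum_{n\ge0}2^{-n}D_m(m+n)\Big).$$
We claim that
$$\mathbb E\mathcal D\le C(\Gamma)\sqrt d.\tag{6}$$

Fix $J$ and consider only the stages with $J_m=J$. If $J>2\Gamma$, each of them has $\kappa_m\gtrsim2^{J/\Gamma}$, so by (2) there are $\lesssim2^{-J/\Gamma}d$ of them. Hence, for every $J$, Lemma 3 gives the bound $O(2^{-J/(4\Gamma)}\sqrt d)$ for any martingale whose length is at most the number of these stages.

For fixed $n$, split these stages by residue modulo $J+n$. Two stages $m<m'$ with the same residue satisfy $m+n\le m'-J$. Applying Lemma 3 to $(a_{m+n})$ along each residue class gives
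$$\mathbb E\sum_{J_m=J}D_m(m+n)\lesssim(J+n)\,2^{-J/(4\Gamma)}\sqrt d.$$

Next let $m_1<m_2<\cdots$ be the sticky stages with $J_m=J$. If $m<m'$ and $m'$ is sticky, then $t_{m'+1}\notin G_m$, so $\tau_m\le m'+1$. Therefore
$$\tau_{m_b}\le m_{b+1}+1\le m_{b+J+2}-J.$$
Stickiness of $m$ is known at time $m+1$. So each $\tau_{m_b}$ is a stopping time, where we take it to be $L$ if $m_b$ does not exist. Split the indices $b$ by residue modulo $J+2$, and apply Lemma 3 to the sampled martingales $(a_{\tau_{m_b}})$. This gives
$$\mathbb E\sum_{J_m=J}\mathbf 1_{m\text{ sticky}}\,D_m(\tau_m)\lesssim(J+2)\,2^{-J/(4\Gamma)}\sqrt d.$$
Summing over $J$ and $n$ with the weights in $\mathcal D$ proves (6).

**Step 5: absorption.** The implicit constants in this step do not depend on $\Gamma$. Put
$$Z_m=\sum_{s\le m-J_m}|a_s|_{M_m},\qquad Z=\sum_mK_m^2Z_m,\qquad Y=\sum_mK_m^{-2}|a_m|_{M_m}.$$
Since $q_m(a)\le\min\{\|a\|_1,K_m|a|_{M_m}\}$, we have $q_m(a_r)\le D_m(r)+2K_mZ_m$. By (5), the left side of (4) is $\lesssim\mathbb E\mathcal D+\mathbb EZ$.

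Apply (3) to the residual vector that attains $D_m(m)$. Using $B_m\preceq M_m$, we get
$$|a_m|_{M_m}\lesssim|a_m|_{B_m}+K_m^2D_m(m)+Z_m.$$
Hence $Y\lesssim\mathcal G+\mathcal D+Z$.

On the other hand, suppose $n=m-s\ge J_m$. Then $n\ge\Gamma$ and $K_m\le2^{n/\Gamma}$. By (2),
$$K_m^2|a_s|_{M_m}=2^{-n/4}K_m^2K_s^2\cdot K_s^{-2}|a_s|_{M_s}\le2^{-n/8}K_s^{-2}|a_s|_{M_s}.$$
Thus
$$Z\lesssim2^{-\Gamma/8}Y\lesssim2^{-\Gamma/8}(\mathcal G+\mathcal D+Z).$$
For a large enough constant $\Gamma$, this makes $Z$ as small a multiple of $\mathcal G+\mathcal D$ as we wish. Together with (6), this proves (4). ∎

## 5. Regular sets of vectors

In §§5–6, implicit constants may depend on two constants $C_1,C_2\ge1$, which are fixed in §7. Define
$$X_i=2^{\ell(i)}\alpha_i\,M^{-1/2}v_iv_i^TM^{-1/2},\qquad P_\ell=2^{-\ell}\sum_{\ell(i)=\ell}X_i.$$
Then $\|X_i\|_F\le1$ in the Frobenius norm, $\sum_\ell P_\ell=I$, and $\operatorname{tr}P_\ell\le k_\ell$.

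A set $A'$ of indices is *$m$-regular* if there are weights $\omega_i\in[2/3,2]$ and a number $\mu\in\{1/3,1/6\}$ such that, for all $\ell>m$,
$$\Big\|\sum_{i\in A',\,\ell(i)=\ell}\omega_iX_i-\mu2^{\ell-m}P_\ell\Big\|_F\le C_2\sqrt{2^{-m}N_\ell+1}.$$
Its *steering matrix* $U$ has the columns $2^{(m-\ell(i))/4}v_i$, for $i\in A'$ with $\ell(i)>m$.

**Lemma 5.** *Let $A'$ be $m$-regular. There is a psd matrix $B\preceq M_m$ with $B^{1/2}=UT$, where $T$ has operator norm at most 1, and with the following property. For every integer $s\ge3$,*
$$M_m\preceq24B+R_s+E_s,\tag{7}$$
*where*

- *$R_s=\sum_i\beta_iv_iv_i^T$ with $\beta_i\ge0$ and $\sum_i\beta_i\lesssim2^s\kappa_m$;*
- *$E_s$ is psd and has rank $\lesssim2^{-s/2}\kappa_m$.*

*Moreover, $B$ is $m$-admissible if $C_0$ is a large enough constant.*

*Proof.* Let $H=M_m^{-1/2}UU^TM_m^{-1/2}$. Let $H_1=\min(H,I)$, defined by spectral calculus, and put $B=M_m^{1/2}H_1M_m^{1/2}$. Then $B\preceq M_m$ and $B\preceq UU^T$. The latter inequality gives the factorization $B^{1/2}=UT$.

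Since $\alpha_i\le2^{-\ell(i)/2}$, we have
$$H\succeq\sum_{i\in A',\,\ell(i)>m}2^{m-\ell(i)}X_i.$$
Let $\mathcal L=\{\ell\ge m+s:N_\ell\ge2^m\}$. By regularity, $12H\succeq\sum_{\ell\in\mathcal L}P_\ell-E$ for a symmetric matrix $E$ with
$$\|E\|_F\lesssim\sum_{\ell\ge m+s}2^{(m-\ell)/2}\sqrt{k_\ell}\lesssim2^{-s/4}\sqrt{\kappa_m}.$$
The other classes $\ell\ge m+s$ have $\operatorname{tr}P_\ell\le2^{m-\ell}$, and these traces sum to at most $1/4$. With $P=\sum_{\ell<m+s}P_\ell$, we obtain
$$12H+P\succeq\tfrac34I-E.$$
Let $\Pi$ be the spectral projection of $12H+P$ onto its eigenvalues below $1/2$. Then $\operatorname{rank}\Pi\le16\|E\|_F^2$. Also $I\preceq24H+\Theta$, where $\Theta=2P+\Pi\preceq3I$.

Split a vector as $a=a'+a''$, according to the eigenvalues of $H$ that are below 1 and at least 1. Then
$$\|a'\|_2^2\le24|a'|_H^2+|a'|_\Theta^2\le24|a'|_{H_1}^2+2|a|_\Theta^2+6\|a''\|_2^2.$$
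Hence $I\preceq24H_1+4P+2\Pi$. Conjugating by $M_m^{1/2}$ gives (7), with
$$R_s=4\cdot2^{-m/2}\sum_{\ell(i)<m+s}\alpha_iv_iv_i^T,\qquad \sum_i\beta_i\le4\sum_{\ell<m+s}2^{(\ell-m)/2}k_\ell\lesssim2^s\kappa_m.$$

Finally, choose $2^s$ of order $K_m^2$, large enough that $\operatorname{rank}E_s<1$. Then (7) gives $|a|_{M_m}^2\lesssim|a|_B^2+K_m^3\|a\|_1^2$, which implies (3). ∎

## 6. One step inside the rounded cube

Let $\eta>0$ be a small constant. Implicit constants do not depend on $\eta$. For $\|y\|_\infty<\sqrt d/\eta$, $w\in(0,\infty)^d$ and $x\ge0$, put
$$\psi_j=(1-\eta^2y_j^2/d)^{-40},\qquad \gamma_{x,j}(w)=\big[(dM_x^{-1}+\operatorname{diag}w)^{-1}\big]_{jj},$$
$$\Phi_x(y,w)=\frac1d\sum_{j=1}^d\Big(w_j+\frac{\psi_j^2+\psi_j^{5/2}\gamma_{x,j}(w)}{w_j}\Big).$$
The inequality $\Phi_x\le4$ confines $y$ to the rounded cube $\{\frac1d\sum_j\psi_j\le2\}$. We need three elementary facts.

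**(F1)** *$\gamma_{x,j}\le1/w_j$, and $\gamma_{x,j}$ is nonincreasing in $x$ and in each coordinate of $w$.* This holds because matrix inversion reverses the psd order.

**(F2)** *$\Phi_x$ is jointly convex in $(y,w)$.* Indeed,
$$1/\gamma_{x,j}=\min\{a^T(dM_x^{-1}+\operatorname{diag}w)a:\ a_j=1\}$$
is positive and concave in $w$. So $\gamma_{x,j}$ is log-convex, as are $\psi_j$ and $1/w_j$. Products of log-convex functions are convex.

**(F3)** *Replacing each $w_j$ by $\max\{w_j,\psi_j\}$ does not increase $\Phi_x$.* This follows from (F1), since $w+\psi^2/w$ decreases for $w\le\psi$.

**Lemma 6.** *Let $\eta$ be sufficiently small. Let $x\in\{m,m+\frac13,m+\frac23\}$ and $x'=x+\frac13$, and suppose that $\Phi_x(y,w)\le4$. Let $U$ be the steering matrix of an $m$-regular set. Let $A$ be a nonempty set of indices with*
$$\sum_{i\in A,\,\ell(i)<m}2^{(m-\ell(i))/2}\le C_2\kappa_m.\tag{8}$$
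*Then there are a weight vector $w'$, an index $i_*\in A$, and a linear map $\Lambda$ with $\|\Lambda v_i\|_2\le4$ for $i\in A$, such that the following holds. Every $e\in\operatorname{span}\{v_i:i\in A\}$ with $\|\Lambda e\|_\infty\le C_1$ can be written as*
$$e=z+U\xi+\theta v_{i_*},\qquad\|\xi\|_\infty\le\varepsilon,\quad|\theta|\le C_1,$$
*where*
$$\Phi_{x'}(y+z,w')\le\Phi_x(y,w)+O(\eta^2\kappa_m/d).\tag{9}$$

*Proof.* By (F3) we may assume that $w_j\ge\psi_j\ge1$, and we then take $w'=w$. Put $W=\operatorname{diag}(w)/d$. For vectors and matrices write $\hat v=W^{1/2}v$ and $\hat B=W^{1/2}BW^{1/2}$. The essential property of the rounded cube is that every $v_i$ is short in this Euclidean structure:
$$\|\hat v_i\|_2^2\le\operatorname{tr}W\le4.\tag{10}$$

Let $f(\lambda)=\lambda/(1+\lambda)$. Then $\gamma_{x,j}=f(\hat M_x)_{jj}/w_j$. For psd matrices $X$ and $Y$,
$$f(X+Y)-f(X)\ \text{ is psd, with trace at most }\min\{\operatorname{tr}Y,\operatorname{rank}Y\}.\tag{11}$$
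This follows from $f(X)=I-(I+X)^{-1}$.

**The map $\Lambda$.** Take $B$ and $T$ from Lemma 5, and let $\delta=\varepsilon/(5C_1)$. Put
$$B_0=\delta^2B,\qquad F=(I+\hat B_0)^{-1},\qquad B_+=M_m+\sum_{i\in A,\,\ell(i)<m}v_iv_i^T,\qquad h_j=\frac{\psi_j^{41/20}}{w_j^2}.$$
Choose an orthogonal matrix $O$ such that
$$O\,f(\hat B_+)^{1/2}F\operatorname{diag}(h)F\,f(\hat B_+)^{1/2}\,O^T$$
is diagonal. Define the linear functional
$$\varphi(v)=\langle\nabla_y\Phi_{x'}(y,w),\,W^{-1/2}F\hat v\rangle,$$
and let $i_*\in A$ maximize $|\varphi(v_i)|$. Set
$$\Lambda v=\Big(F\hat v,\ \ TB_0^{1/2}W^{1/2}F\hat v,\ \ Of(\hat B_+)^{-1/2}\hat v,\ \ \varphi(v)/\varphi(v_{i_*})\Big).$$
The last entry is read as 0 if $\varphi(v_{i_*})=0$.

Let $i\in A$. The first two blocks of $\Lambda v_i$ have total squared norm at most $\hat v_i^TF\hat v_i\le4$. The third has squared norm $\|\hat v_i\|_2^2+|v_i|_{B_+^{-1}}^2\le5$, by (2) and (10). The last has modulus at most 1. So $\|\Lambda v_i\|_2\le4$.

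**The decomposition.** Let $\theta$ be the last entry of $\Lambda e$, and put $e'=e-\theta v_{i_*}$. Then $\varphi(e')=0$ and $\|\Lambda e'\|_\infty\le5C_1$. Put $z=W^{-1/2}F\hat e'$. We have
$$e'-z=B_0W^{1/2}F\hat e'=U\xi,$$
where $\xi$ is $\delta$ times the second block of $\Lambda e'$. Thus $\|\xi\|_\infty\le\varepsilon$. The first and third blocks give
$$\|\hat z\|_\infty\lesssim1,\qquad\sum_jh_j\hat z_j^2\lesssim\sum_jh_j\Xi_{jj},\qquad\text{where }\Xi=Ff(\hat B_+)F.\tag{12}$$

**Taylor expansion.** Replacing $y$ by $y+z$ moves $s_j=\eta y_j/\sqrt d$ by $\eta\hat z_j/\sqrt{w_j}$. This has modulus $\lesssim\eta(1-s_j^2)$. For small $\eta$, the quantity $1-s_j^2$ therefore changes by at most a factor 2 along the segment.

For $a\in\{2,5/2\}$, the second derivative of $\psi_j^a$ with respect to $s_j$ is $\lesssim\psi_j^{a+1/20}$. Also $\psi_j^{1/2}\gamma_{x',j}\le1$. The first-order term is $\varphi(e')=0$. With $\Delta=f(\hat M_x)-f(\hat M_{x'})$, (12) gives
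$$\Phi_{x'}(y+z,w)-\Phi_x(y,w)\le\frac{C\eta^2}d\sum_jh_j\Xi_{jj}-\frac1d\sum_jh_j\psi_j^{9/20}\Delta_{jj}.\tag{13}$$

**Comparing $\Xi$ with $\Delta$.** We claim that, for each integer $s\ge3$, there is a psd matrix $\Xi_s$ with
$$\Xi\preceq C2^{2s}\Delta+\Xi_s,\qquad\operatorname{tr}\Xi_s\lesssim2^{-s/2}\kappa_m.\tag{14}$$

Let $D=f(\hat B_+)-f(\hat B_0)$, so that $0\preceq D\preceq F$. Then
$$FDF\preceq2D+2(I-F)D(I-F)\preceq2D+2F(I-F)^2.$$
We have $\Xi=FDF+F^2(I-F)$ and $f(\lambda)-f(\lambda/2)\ge\lambda/(2(1+\lambda)^2)$. Therefore
$$\Xi\preceq2D+2F(I-F)\preceq4\big(f(\hat B_+)-f(\hat B_0/2)\big).\tag{15}$$

By (2) and (8), $\operatorname{tr}\big(M_m^{-1}(B_+-M_m)\big)\lesssim\kappa_m$. Hence $B_+\preceq2^{s+1}M_m+E'$ for a psd matrix $E'$ of rank $\lesssim2^{-s}\kappa_m$. In the other direction, (7) gives
$$\delta^22^{-2s}M_m\preceq B_0/2+2^{-2s}R_s+E_s,$$
and $\operatorname{tr}\hat R_s\lesssim2^s\kappa_m$ by (10). Applying (11) to both inequalities, we deduce from (15) that
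$$\Xi\preceq4\big(f(2^{s+1}\hat M_m)-f(\delta^22^{-2s}\hat M_m)\big)+\Xi_s,$$
with $\Xi_s$ as in (14). At an eigenvalue $\lambda$ of $\hat M_m$, the bracket is $\lesssim2^{2s}\lambda/(1+\lambda)^2$, whereas $\Delta$ is $\gtrsim\lambda/(1+\lambda)^2$. This proves (14).

For coordinate $j$, use (14) with the least $s\ge3$ such that $2^s\ge\psi_j^{1/5}$. For this $s$ we have $2^{2s}\lesssim\psi_j^{9/20}$ and $h_j\le\psi_j^{1/20}\le2^{s/4}$. Hence
$$\sum_jh_j\Xi_{jj}\lesssim\sum_jh_j\psi_j^{9/20}\Delta_{jj}+\kappa_m\sum_{s\ge3}2^{-s/4}.$$
For small $\eta$, substituting this into (13) proves (9). ∎

## 7. Proof of Theorem 1

### 7.1. Fractional orderings

For each *colour* $\sigma\in\{0,1,2\}$, cut $\mathbb T$ at the points $\sigma/3+2^{-n}\mathbb Z$. The pieces are the *arcs of level $n$* of that colour. The following facts are immediate.

- A point of $G_m$ is an endpoint of level-$(m+1)$ arcs for exactly one colour. For the other two colours, it is interior to an arc at both levels $m$ and $m+1$.
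- A level-$m$ arc has five interior points in $G_m$.
- The midpoints of the level-$m$ arcs are distinct points of $G_m\setminus G_{m-1}$.

Each index $i$ will have a colour and a probability measure $\mu_i$ on $\mathbb T$. An index is either *active* or *placed*. For a placed index, $\mu_i$ is a point mass.

An active index is assigned to an arc $I$ of its own colour. It also carries a function $\rho_i:\mathbb T\to[1/2,3/2]$ that is constant on the cells of the current grid. Its measure $\mu_i$ has density $\rho_i\mathbf 1_I/\int_I\rho_i$. Put
$$\omega_i=|I|\Big/\int_I\rho_i\ \in[2/3,2].$$
Let $A_I$ be the set of active indices assigned to $I$.

We keep a right-continuous path $S:\mathbb T\to\mathbb R^d$ with $dS=\sum_iv_i\,d\mu_i$. Initially all arcs have level 0 and $\rho_i\equiv1$. Since $\sum_iv_i=0$, we may start with $S\equiv0$. Each later operation changes some $\mu_i$ by a measure of total mass zero on an arc. We then add to $S$ the vector $v_i$ times the primitive of that measure which vanishes at the ends of the arc and outside it.

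For every current arc $I$, of level $n$, and every active class $\ell$, we maintain
$$\sum_{i\in A_I,\,\ell(i)=\ell}\omega_i\le2^{-n}N_\ell+2C_1,\tag{16}$$
$$\Big\|\sum_{i\in A_I,\,\ell(i)=\ell}\omega_iX_i-\tfrac132^{\ell-n}P_\ell\Big\|_F\le C_2\sqrt{2^{-n}N_\ell+1}.\tag{17}$$
In particular, $A_I$ is $m$-regular when $n\in\{m,m+1\}$ and all classes $\ell>m$ are active.

To choose the colours within class $\ell$, write the $X_i$ in an orthonormal basis of their span, which has dimension at most $N_\ell$. Apply (R) with $p_i=1/3$ to select colour 0. Then apply it with $p_i=1/2$ to divide the rest. The Frobenius errors are $O(\sqrt{N_\ell})$, so (16) and (17) hold for $n=0$.

### 7.2. Steering

During stage $m$, let $\chi_t$ be the piecewise affine function that equals 1 at $t\in G_m$ and 0 at the other points of $G_m$.

Suppose that $t$ is interior to a current arc $I$. Let $U$ be the steering matrix of $A_I$, and let $\|\xi\|_\infty\le\varepsilon$. To *steer by $U\xi$ at $t$* means to add $2^{(m-\ell(i))/4}\xi_i\,d\chi_t$ to $\mu_i$, for each $i\in A_I$ with $\ell(i)>m$. This adds $\chi_tU\xi$ to $S$.

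The operation is realized by changing $\rho_i$ by at most $9\varepsilon2^{(m-\ell(i))/4}$ on the two cells adjacent to $t$. It preserves $\int_I\rho_i$, and therefore (16) and (17).

We will steer at each grid point at most four times per stage. So the total change of $\rho_i$ at any point is at most
$$72\varepsilon\sum_{n\ge1}2^{-n/4}<\tfrac12.$$
Hence $\rho_i$ does stay in $[1/2,3/2]$.

### 7.3. Stage $m$

We play the game of §4, and the construction itself supplies the opponent's moves. At the start of stage $m$, all arcs have level $m$ and
$$S=y+\sum_{r<m}(c_r+u_r).\tag{18}$$
Here $y$ is continuous and affine on the grid cells. There are also weights $w(t)$ at the grid points such that
$$\Phi_m(y(t),w(t))\le3+\frac{C\eta^2}d\sum_{r<m}\kappa_r.\tag{19}$$
Initially $y=0$ and $w=(1,\dots,1)$. By (F2), inequality (19) passes from $G_{m-1}$ to $G_m$ when $y$ and $w$ are interpolated. By (2), we can fix $\eta$ so small that the right side of (19) never exceeds 4.

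Start with $u_m=0$ and perform three steps.

**(a) The game move.** For each $t\in G_m$, choose an arc with $t$ in its interior. Let $B_{m,t}$ be the matrix that Lemma 5 gives for the set of indices of this arc. Proposition 4 supplies a vector
$$c_m(t)=B_{m,t}^{1/2}\zeta_t=U(T\zeta_t),\qquad\|T\zeta_t\|_\infty\le\varepsilon.$$
Steer by this vector at $t$. Altogether this adds $c_m$ to $S$.

**(b) Placing.** For every active class $\ell\le m$ with $N_\ell\le2^m$, place each of its indices at the midpoint of its arc. Add the resulting change of $S$ to $u_m$.

A class $\ell<m$ that is active at the start of stage $m$ has $N_\ell>2^{m-1}$. Hence $\kappa_m>2^{0.99(m-\ell)-1}$, and so $2^{m-\ell}\le K_m^3$. This has two consequences.

- By (2), every vector that is active at the start of stage $m$ lies in $Q_m$.
- At most $1+3\log K_m$ classes are placed at this stage. By (16), each has $O(1)$ indices per arc.

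After placing, each active class $\ell<m$ has $N_\ell>2^m$. By (16), it has $O(2^{\ell-m}k_\ell)$ indices per arc. So every $A_I$ satisfies (8), if $C_2$ is large enough in terms of $C_1$.

**(c) Halving.** For $\sigma=0,1,2$ in turn, we halve all arcs of colour $\sigma$. In doing so we pass from $\Phi_x$ to $\Phi_{x+1/3}$, where $x=m+\sigma/3$.

Let $I$ be such an arc, with halves $I^0$ and $I^1$. For $i\in A_I$, let $p_i=\mu_i(I^1)$. Let $\mu_i^0$ and $\mu_i^1$ be the conditional measures on the two halves, and let $\omega_i^0$ and $\omega_i^1$ be the corresponding weights. Sending each $i$ to the half $I^{x_i}$ changes $S(t)$ by
$$e(t)=\sum_{i\in A_I}(x_i-p_i)\,b_i(t)\,v_i,$$
where $b_i$ is the primitive of $\mu_i^1-\mu_i^0$. The function $b_i$ is affine on the grid cells, and $|b_i|\le1$.

For each of the five grid points $t$ interior to $I$, choose a current arc *of another colour* with $t$ in its interior. Let $U_t$ be its steering matrix. If $A_I$ is nonempty, apply Lemma 6 to $(y(t),w(t))$, $U_t$ and $A_I$, obtaining a map $\Lambda_t$.

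To each $i\in A_I$ associate a vector with the following blocks:

- the five blocks $b_i(t)\Lambda_tv_i$;
- the entries $(\omega_i^0,\omega_i^1,\omega_i^0X_i,\omega_i^1X_i)$, in a block reserved for the class of $i$.

Here $X_i$ is written in an orthonormal basis of the span of the matrices of its class in $A_I$. These vectors have Euclidean norm at most 10. Choose the $x_i$ by (R), and let $C_1$ be the resulting absolute bound on all coordinates.

We first check (16) and (17). Since $p_i\omega_i^1=(1-p_i)\omega_i^0=\omega_i/2$, each weighted sum for a half equals one half of the corresponding sum for $I$, plus an error. For (16), the error is at most $C_1$, so (16) persists. For (17), the Frobenius error is at most $C_1$ times the square root of the number of indices of the class in $A_I$. By (16), this is at most $C'\sqrt{2^{-m}N_\ell+1}$, where $C'$ depends only on $C_1$. So (17) persists provided $\sqrt2\,(C_2/2+C')\le C_2$. Fix an absolute constant $C_2$ that meets this and the earlier requirements.

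Since $\|\Lambda_te(t)\|_\infty\le C_1$, Lemma 6 gives a decomposition
$$e(t)=z_t+U_t\xi_t+\theta_tv_{i_*(t)}.$$
We now make three updates at each such $t$:

- steer by $-U_t\xi_t$ at $t$;
- add $\chi_tz_t$ to $y$, and replace $w(t)$ by the weights $w'$ of Lemma 6;
- add $\chi_t\theta_tv_{i_*(t)}$ to $u_m$.

The steering does not touch any index of colour $\sigma$. The total change in $S$ equals the total change in $y+u_m$, because both are affine on the cells and they agree on $G_m$. At grid points where no update is made, the potential does not increase, by (F1). After all three colours have been treated, (18) and (19) hold for $m+1$.

It remains to check that $u_m$ is a legal move. At any point, it is a sum of $O(\log K_m)$ terms. Each term is a vector of $Q_m$ times a bounded scalar function. These functions are $O(2^m)$-Lipschitz, apart from jumps at midpoints of level-$m$ arcs, and those midpoints lie in $G_m\setminus G_{m-1}$. So $u_m$ is $m$-admissible for an absolute constant $C_0$. The constants have been chosen in the order $C_1$, $C_2$, and then $C_0$ and $\eta$.

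### 7.4. Conclusion

After some finite number $L$ of stages, every index has been placed at a point of $G_L\setminus\{0\}$. We have $\|y\|_\infty<\sqrt d/\eta$ everywhere. By (18) and Proposition 4, $\|S(t)\|_\infty\lesssim\sqrt d$ for all $t\in G_L$.

Order the vectors by their positions in $(0,1)$, breaking ties arbitrarily. The sum of the vectors placed in $(0,t]$ is $S(t)-S(0)$. Each position receives vectors from only one arc at one stage. It therefore holds $O(\log(2d))=O(\sqrt d)$ vectors. Hence every partial sum has maximum norm $O(\sqrt d)$. ∎

## 8. Proof of Corollary 2

Reis and Rothvoss [RR] proved that, for every zonotope $Z\subset\mathbb R^d$ and $0<\epsilon\le1/2$, there is a zonotope $Z'$ with $O(d/\epsilon^2)$ segments such that $(1-\epsilon)Z\subset Z'\subset(1+\epsilon)Z$. Zonoids are limits of zonotopes. So, if the unit ball $B_X$ is a zonoid, there is a linear map $T:\mathbb R^n\to X$ with $n=O(d)$ and
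$$B_X\subset T([-1,1]^n)\subset2B_X.$$

Given a zero-sum family in $B_X$, lift it to $[-1,1]^n$. The mean of the lifts lies in $[-1,1]^n\cap\ker T$. Subtracting it gives zero-sum lifts in $[-2,2]^n$. Order these by Theorem 1 and apply $T$. This proves $S(X)=O(\sqrt d)$.

For $2\le p\le\infty$, the unit ball of $\ell_p^d$ is a zonoid, because the dual space embeds isometrically in $L_1$. For $1\le p\le2$, comparison with the Euclidean norm gives $S(\ell_p^d)\le d^{1/p-1/2}S(\ell_2^d)\lesssim d^{1/p}$.

The matching lower bounds are standard. Let $d\ge2$.

For $p\le2$, take the $d$ vectors $e_i-\frac1d(1,\dots,1)$. They sum to zero and have norm at most 2. Any $\lfloor d/2\rfloor$ of them have a sum of norm at least $d^{1/p}/3$.

For $p\ge2$, let $n\in(d/2,d]$ be a power of two. Take the columns of the $n\times n$ Sylvester–Hadamard matrix with its all-ones row deleted. They sum to zero and have norm at most $n^{1/p}$. Any $n/2$ of them have a sum of Euclidean norm $n/2$, and hence of $\ell_p$ norm at least $n^{1/p}\sqrt n/2$. ∎
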